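\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Computational Threshold for Counting Colorings\\ and Independent Sets of Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Proper colorings and weighted independent sets of hypergraphs are the standard test cases for approximate counting in the regime of the Lov\'asz local lemma.

On graphs of maximum degree $\Delta$, the work of Weitz and Sly places the computational threshold of the hard-core model at activity $(1+o(1))e/\Delta$. For $k$-uniform hypergraphs with $k\ge3$, the known algorithms and hardness results do not meet. For $q$-colorings they differ by a power of $q$.

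We locate the threshold for both models. For every fixed even $k\ge4$ and large $q$, the number of proper $q$-colorings has a deterministic fully polynomial approximation scheme when $\Delta\le(e-\eps)q^{k/2}$. It has no randomized scheme when $\Delta\ge(e+\eps)q^{k/2}$, unless $\mathrm{NP}=\mathrm{RP}$. The same holds for the hard-core model at small activity $\lambda$, with $1/\lambda$ in place of $q$. For odd $k$ we determine the order of the threshold. The algorithm evaluates a computation tree whose nodes carry types, and we prove contraction using a statistic and type-dependent weights, in the manner of Restrepo, Shin, Tetali, Vigoda and Yang. The method also approximately counts the solutions of $k$-CNF formulas of degree up to an absolute constant times $2^{k/2}$.
\end{abstract}

\section{Introduction}

This paper concerns the complexity of two counting problems on a $k$-uniform hypergraph $H$ of maximum degree at most $\Delta$. The first is to count the \emph{proper $q$-colorings} of $H$, the colorings of its vertices that leave no edge monochromatic. The second is to compute the \emph{hard-core partition function} $\sum_I\lambda^{|I|}$. Here $\lambda>0$ is the activity, and $I$ ranges over the vertex sets that contain no edge.

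We ask for which fixed parameters these quantities can be approximated to relative error $\eps'$ in time polynomial in $|H|$ and $1/\eps'$. Such an algorithm is an FPTAS if it is deterministic and an FPRAS if it is randomized.

For the hard-core model on graphs the answer is known. Let $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta}\sim e/\Delta$ be the uniqueness threshold of the $\Delta$-regular tree. Weitz \cite{Weitz} gave an FPTAS below $\lambda_c(\Delta)$, and there is no FPRAS above it unless $\mathrm{NP}=\mathrm{RP}$ \cite{Sly,SS}.

For hypergraphs, spatial mixing does not identify the threshold. Fixing vertices can shrink every edge to size two, so strong spatial mixing fails long before the problem becomes hard \cite{BGGGS}.

\subsection{Earlier work and present results}

Bordewich, Dyer and Karpinski \cite{BDK} analyzed the Glauber dynamics for both models. Moitra \cite{Moitra} gave the first counting algorithm for general $k$-CNF formulas of degree exponential in $k$, and Guo, Liao, Lu and Zhang \cite{GLLZ} extended his method to colorings. Later work, including \cite{JPV,WY}, improved the exponents.

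The strongest general bound known to us is the counting local lemma of Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ}. It requires the probability of violating a constraint, times the square of the dependency degree, to be at most a small constant. For colorings this means $\Delta=O(q^{(k-1)/2}/k)$, and for $k$-CNF formulas it means $\Delta=O(2^{k/2}/k)$. For the hard-core model at small activity it means $\Delta=O(\lambda^{-k/2}/k)$; see also \cite{LWYY}. At $\lambda=1$, Hermon, Sly and Zhang \cite{HSZ} gave an FPRAS for $\Delta$ up to a small constant times $2^{k/2}$.

In the other direction, Bez\'akov\'a et al.\ \cite{BGGGS} proved that counting independent sets is hard for $\Delta\ge5\cdot2^{k/2}$. Galanis, Guo and Wang \cite{GGW} proved that counting colorings is hard for $\Delta\ge5q^{k/2}$ when $q$ and $k$ are even. For colorings this leaves a gap of order $k\sqrt q$ at even $k$.

We close these gaps for fixed $k$ and large degree. Put $p=1/q$ for colorings and $p=\lambda/(1+\lambda)$ for the hard-core model. Theorem~\ref{thm:main} gives the following for both models and all sufficiently small $p$.

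\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Edge size & FPTAS & No FPRAS unless $\mathrm{NP}=\mathrm{RP}$\\
\hline\hline
even $k\ge4$ & $\Delta\le(e-\eps)\,p^{-k/2}$ & $\Delta\ge(e+\eps)\,p^{-k/2}$\\
\hline
odd $k\ge3$ & $\Delta\le\gamma_k\,p^{-(k+1)/2}$ & $\Delta\ge C_0\,p^{-(k+1)/2}$\\
\hline
\end{tabular}
\end{center}

Here $\gamma_k>0$ depends only on $k$, and $C_0$ is absolute. For colorings with $k=3$, the hardness result assumes that $q$ is even.

For even $k$, the hard-core threshold is therefore $\lambda\sim(e/\Delta)^{2/k}$, which extends the formula for graphs. For $3$-uniform hypergraphs, $O(\sqrt\Delta)$ colors suffice for counting, where the earlier bounds need order $\Delta$. Section~\ref{sec:sat} removes the factor $k$ from the bound for $k$-CNF formulas. We do not determine the sharp constant for odd $k$ or for $k$-CNF formulas.

Our method comes from the work of Restrepo, Shin, Tetali, Vigoda and Yang \cite{RSTVY} on the square lattice. They attach types to the nodes of Weitz's tree and pass each marginal through a statistic. They then ask for contraction only after weighting each node according to its type. We apply this criterion to a different tree, with infinitely many types.

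Several other ingredients have precedents. Removing constraints one at a time, and recursing on the probability that a constraint is violated, follows \cite{WY,LWYZZ}. Weights that amortize the shrinking of clauses appear in \cite{BGGGS}, which builds on the recursion of Liu and Lu \cite{LL}. Testing a single value of a variable is in the spirit of the lopsided local lemma \cite{ES}. Our algorithmic proofs are self-contained. The hardness proofs use one theorem each from \cite{SS} and \cite{GSV}.

\section{Preliminaries and Proof Approach}

\subsection{Formulas}

Fix a rational $p\in(0,1)$. We consider independent variables with finite domains. Some values of each variable are designated, and each designated value has probability exactly $p$. The remaining values, if any, are merged into one. A \emph{literal} is a statement ``$v=a$'' with $a$ designated, so a variable has at most $1/p$ literals.

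A \emph{clause} $A$ is a set of literals on distinct variables, and its \emph{width} is $|A|$. It is \emph{violated} when all its literals hold. In particular, the empty clause is always violated. Families of clauses may have repeated members, and $Z(F)$ is the probability that no clause of the family $F$ is violated.

A \emph{$(p,k,\Delta)$-formula} is a family of clauses of width $k$ in which every literal occurs at most $\Delta$ times. Both of our models are of this form.
\begin{itemize}
\item For colorings, each edge gives one clause per color. The number of proper colorings is $q^{|V(H)|}Z(F)$.
\item For the hard-core model, each vertex has the single literal ``occupied'' and each edge gives one clause. The partition function is $(1+\lambda)^{|V(H)|}Z(F)$.
\end{itemize}

\subsection{A Tree Representation}\label{sec:tree}

A \emph{state} consists of a set $X$ of \emph{excluded} literals and two families of clauses, $E$ and $P$, neither of which uses an excluded literal. The members of $P$ are called \emph{petals}. We write the state as $(E,P)$ and leave $X$ implicit.

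Let $\pi$ be the product measure conditioned on no excluded literal holding. From now on $Z$ is computed under $\pi$. Let $u_v$ be $p$ times the number of excluded literals of $v$, so that every other literal of $v$ has probability $p/(1-u_v)$. When a variable is assigned a value, we discard it together with its excluded literals.

Write $\pi(A)$ for the probability that the clause $A$ is violated. The \emph{mass} of a family is the sum of these probabilities. Let $\mu_E$ be $\pi$ conditioned on no clause of $E$ being violated, and define
\[
Y(E,P)=\frac{Z(E\cup P)}{Z(E)},\qquad
R(E,A,P)=\frac{\mu_E(A\text{ is violated and no petal is violated})}{\pi(A)}.
\]
We abbreviate $R(E,A,\emptyset)$ to $R(E,A)$. The following identities are direct consequences of the definition of conditional probability.

\medskip\noindent\textbf{Deleting} a clause $d\in E$:
\begin{equation}\label{eq:delete}
Y(E,P)=\frac{Y(E-d,P)-\pi(d)R(E-d,d,P)}{1-\pi(d)R(E-d,d)}.
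\end{equation}

\noindent\textbf{Expanding} a petal $T\in P$:
\begin{equation}\label{eq:expand}
Y(E,P)=Y(E,P-T)-\pi(T)R(E,T,P-T).
\end{equation}

\noindent\textbf{Absorbing} $P=\{T_1,\dots,T_n\}$:
\begin{equation}\label{eq:absorb}
Y(E,P)=\prod_{i=1}^n\bigl(1-\pi(T_i)R(E\cup\{T_1,\dots,T_{i-1}\},T_i)\bigr).
\end{equation}

\noindent\textbf{Fixing} a partial assignment $A$. Let $E^A$ consist of the clauses of $E$ that avoid the variables of $A$, and let $d_1,d_2,\dots$ be the other clauses of $E$. Form $P^A$ from $P\cup\{d_1,d_2,\dots\}$ by dropping the clauses that contradict $A$ and removing the literals of $A$ from the rest. Then
\begin{gather}
R(E,A,P)=\Gamma(E,A)\,Y(E^A,P^A),\label{eq:fix}\\
\Gamma(E,A):=\frac{Z(E^A)}{Z(E)}=\prod_i\bigl(1-\pi(d_i)R(E^A\cup\{d_1,\dots,d_{i-1}\},d_i)\bigr)^{-1}.\label{eq:Gamma}
\end{gather}

\noindent\textbf{Fully testing} a variable $v$ that occurs in no clause of $E$:
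\begin{equation}\label{eq:full}
Y(E,P)=\sum_a\pi(v=a)\,Y(E,P^{v=a}).
\end{equation}

\noindent\textbf{Partially testing} a literal $\ell$ that occurs in no clause of $E$:
\begin{equation}\label{eq:partial}
Y(E,P)=w\,Y(E^\ell,P^\ell)+(1-w)\,Y'(E,P'),\qquad w=\mu_E(\ell)=\pi(\ell)\Gamma(E,\ell).
\end{equation}
Here $P'$ is $P$ without the petals containing $\ell$, and $Y'$ is computed with $\ell$ added to $X$. A test creates no new petals, because every clause of $E$ at the tested variable contradicts $\ell$.

\begin{lemma}\label{lem:apriori}
Suppose that the clauses of $E$ have width between $1$ and $k$, and that those at any one variable have mass at most $\tau\le1/(4k)$. Then $Z(E)>0$. Moreover, for $|A|\le k$ we have $1\le\Gamma(E,A)\le1+4k\tau$ and $R(E,A,P)\le2$.
\end{lemma}

\begin{proof}
We use induction on $|E|$. For $d\in E$ we have $Z(E)=Z(E-d)(1-\pi(d)R(E-d,d))>0$. The product in \eqref{eq:Gamma} is at most $(1-2k\tau)^{-1}\le1+4k\tau\le2$. Finally, $R\le\Gamma$ because $Y\le1$.
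\end{proof}

\subsection{Outline of the Proof}

Let $k=2m$ and $\Delta\approx cp^{-m}$. Fixing a set of $m$ literals creates at most $\Delta$ petals of width $m$, each violated with probability about $p^m$. Absorbing them gives Weitz's recursion for the hard-core model with degree $\Delta$ and activity $p^m$, which contracts when $c<e$.

The other petals turn out to be small perturbations. Wider petals have little total mass, so we expand them. A narrower petal is violated with probability at least $p^{m-1}$, and testing it disturbs much less mass than this. The comparison works because we test literals. Testing whole variables would disturb $1/p$ times as much mass.

The main difficulty is that absorbed petals and excluded literals accumulate as the recursion descends. We remove them before they become too dense, and we pay for the removal with a weight that has been rising while they accumulated.

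\section{Branching Rules and Approximate Counting}

\subsection{Definition of Branching Rules}

The computation tree has \emph{$Y$-nodes} $(E,P)$ and \emph{$R$-nodes} $(E,A,P)$. The type of a node is its entire description. A $Y$-node is \emph{trivial} if $P=\emptyset$ or $P$ contains the empty clause. Its value is then $1$ or $0$ respectively.

An $R$-node is always evaluated by \eqref{eq:fix} and \eqref{eq:Gamma}. A \emph{branching rule} assigns one of four moves to each nontrivial $Y$-node: delete a clause, expand a petal, absorb $P$, or \emph{test a literal $\ell$ at level $\eta$}. If $v$ is the variable of $\ell$, the last move means the following.
\begin{itemize}
\item If $u_v<\eta$, delete the clauses of $E$ containing $\ell$ one at a time, and then partially test $\ell$.
\item If $u_v\ge\eta$, delete the clauses of $E$ at $v$ one at a time, and then fully test $v$.
\end{itemize}
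The children of a node are the $Y$- and $R$-quantities from which its move computes it. Every computed value of $Y$, including those between successive deletions, is clipped to $[0,1]$. Every computed value of $R$ is clipped to $[0,2]$.

Each rule comes with a class of \emph{admissible} states. This class contains the $(p,k,\Delta)$-formulas with $X=P=\emptyset$. It is closed under taking subfamilies of $E$ and $P$, and under passing to children. In every admissible state we require that
\begin{itemize}
\item all members of $E\cup P$ have width at most $k$, and each literal occurs in at most $\Delta$ of them;
\item $\pi(A)\le2p^{|A|}$ whenever $|A|\le k$;
\item $E$ satisfies the hypothesis of Lemma~\ref{lem:apriori}, for a fixed $\tau$.
\end{itemize}

Now fix $c\in[0,3)$, and give each node a weight $W\ge1/3$. Suppose that the values $x_i$ of the children of a node move along Lipschitz paths within their ranges, with $|\dot x_i|\le(1+cx_i)W_i$. Trivial children stay at their true values. We say that the node has \emph{factor at most $\theta$} if its computed value $x$ then satisfies
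\[
|\dot x|\le\theta\,(1+cx)\,W\quad\text{almost everywhere.}
\]
Clipping never violates this bound, since a clipped value has derivative zero almost everywhere.

\begin{definition}
A branching rule satisfies \emph{Condition $(\star)$} if there is a $\theta<1$ such that every admissible nontrivial node has factor at most $\theta$.
\end{definition}

In terms of the messages $m=\log(1+cx)$, this says $\sum_iW_i|\partial m/\partial m_i|\le\theta W$. That is the weighted contraction condition of \cite{RSTVY}. Our statistic is also theirs, up to an affine change, when theirs is written in terms of occupation ratios.

\subsection{Implications of Contraction}

\begin{lemma}\label{lem:fptas}
Fix $p,k,\Delta$. Suppose that a polynomial-time computable branching rule satisfies Condition $(\star)$. Suppose also that the nodes $(F,d,\emptyset)$ have bounded weight when $F$ is a $(p,k,\Delta)$-formula and $X=\emptyset$. Then there is an FPTAS for $Z$ on $(p,k,\Delta)$-formulas.
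\end{lemma}

\begin{proof}
For $F=\{d_1,\dots,d_M\}$ we have
\[
Z(F)=\prod_i\bigl(1-p^kR(\{d_1,\dots,d_{i-1}\},d_i)\bigr),
\]
and each factor is at least $1/2$. It is therefore enough to estimate each $R$ within an additive error of order $\eps'/M$.

Truncate the tree at depth $L$. Following \cite{RSTVY}, we interpolate the boundary values: each nontrivial leaf receives $y$ times its true value, where $y\in[0,1]$. At $y=1$ every node has its true value, by Lemma~\ref{lem:apriori}. The algorithm evaluates the tree at $y=0$.

At a leaf, $|\dot x|\le2\le6(1+cx)W$. By induction using Condition $(\star)$, the root satisfies $|\dot x|\le6\theta^L(1+cx)W\le42\,\theta^LW$. Hence $L=O(\log(M/\eps'))$ suffices.

A move other than absorption has boundedly many children, each with at most $|P|+k\Delta$ petals. Absorption has $|P|$ children, none of which has petals. By induction on $L$, the tree below a node has size at most $(|P|+1)B^L$ for a constant $B$. The rational numbers involved likewise have bit length $e^{O(L)}$.
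\end{proof}

\section{Establishing Contraction}

\subsection{The Cost of a Move}

Our weights come from a potential $\Phi\ge-1$ on admissible states. The $Y$-node $(E,P)$ has weight $e^{\Phi(E,P)}$. The $R$-node $(E,A,P)$ has weight $e^{\Phi(E,P)+a}$, where $a\in[0,a_{\max}]$ may depend on the node.

In each application, removing clauses from $E$ does not increase $\Phi$, and removing any set of petals increases it by at most $1$. Put $\Lambda=e^{a_{\max}+1}$. Then every $R$-child of a node of weight $W$ has weight at most $\Lambda W$, except possibly in an absorption.

\begin{lemma}\label{lem:cost}
Assume that $\Lambda k\tau$ is below a small absolute constant, and that $p\le1/4$ if partial tests are used. The following hold at a node of weight $W$, with absolute implied constants.
\begin{enumerate}
\item[(a)] Suppose a move first deletes a family of mass $\mu\le\tau$, and the rest of the move has factor at most $\alpha\le2$ relative to $W$. Then the whole move has factor at most $\alpha+O(\Lambda\mu)$.
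\item[(b)] Expanding $T$ has factor at most $W'/W+O(\Lambda\pi(T))$, where $W'\le W$ is the weight of $(E,P-T)$.
\item[(c)] Let a test have branch values $x_i$, coefficients $w_i$ and branch weights $W_i$, where we put $W_i=0$ if the branch has an empty petal. Let $x=\sum_iw_ix_i$ and $\hat w_i=w_i(1+cx_i)/(1+cx)$. Then
\[
\sum_i\hat w_i=1,\qquad w_i/4\le\hat w_i\le4w_i,
\]
and the branch where $\ell$ holds has $w_i\ge p$. A full test satisfies $|\dot x|\le(1+cx)\sum_i\hat w_iW_i$. For a partial test, $w\le4p$, and the same bound holds with an extra term $O(\Lambda p\mu_v)W$, where $\mu_v$ is the mass of $E$ at $v$.
\item[(d)] An $R$-node whose $Y$-child has weight $W'\le W$ has factor at most $W'/W+O(\Lambda k\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $R$-child below has speed at most $7\Lambda W$.

For (a), one deletion computes $x=(x_1-\pi(d)r_1)/(1-\pi(d)r_2)$ with $x_1\in[0,1]$ and $r_1,r_2\in[0,2]$. Thus $x=x_1+O(\pi(d))$ and $\partial x/\partial x_1=1+O(\pi(d))$, while $\partial x/\partial r_j=O(\pi(d))$. The factor therefore grows from $\alpha$ to at most $\alpha+O((\alpha+\Lambda)\pi(d))$. Summing over the family gives (a). Part (b) is the same calculation without the denominator.

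Now consider a product of the form \eqref{eq:Gamma} over a family of mass $\mu\le k\tau$. For all values of its inputs in $[0,2]$, it lies in $[1,1+4k\tau]$ and has speed $O(\Lambda\mu)W$. In \eqref{eq:partial} this gives $p\le w\le4p$ and $|\dot w|=O(\Lambda p\mu_v)W$. Part (c) follows by differentiating and using $1\le1+cx_i\le4$.

For (d), write $x=\Gamma x_1$ and use $\Gamma(1+cx_1)\le\Gamma(1+cx)$.
\end{proof}

Let $m=\lceil k/2\rceil$, and call a petal \emph{narrow} if its width is less than $m$. Put $\chi_j=(p/20)^j$. Define $\chi(P)=\chi_j$ if the narrowest petal has width $j<m$, and $\chi(P)=0$ if no petal is narrow. The next lemma records the gain from testing a narrow petal.

\begin{lemma}\label{lem:narrow}
Let $\Phi=\Phi_0-\chi$. Suppose we test a literal of a narrowest petal, of width $j\in[1,m-1]$, and that $\Phi_0$ increases by at most $\zeta$ in every branch. Then $\sum_i\hat w_iW_i\le e^{\zeta-\chi_{m-1}}W$.
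\end{lemma}

\begin{proof}
Let $U=e^{\Phi_0+\zeta}$, with $\Phi_0$ evaluated at the parent. Every branch has $W_i\le U$.

In the branch where the literal holds, the petal shrinks to width $j-1$. That branch either has an empty petal or has $\chi\ge\chi_{j-1}$. In both cases $W_i\le U(1-\chi_{j-1}/2)$, and also $\hat w_i\ge p/4$. Hence
\[
\sum_i\hat w_iW_i\le U(1-2.5\chi_j)\le e^{\zeta-1.5\chi_j}W.\qedhere
\]
\end{proof}

\subsection{Odd Width}

The odd case needs no absorption, so we treat it first.

\begin{theorem}\label{thm:odd}
For each odd $k\ge3$ there is a $\gamma_k>0$ such that $Z$ has an FPTAS on $(p,k,\Delta)$-formulas whenever $\Delta\le\gamma_kp^{-(k+1)/2}$.
\end{theorem}

\begin{proof}
Write $k=2m-1$ and $\Delta=\lfloor\gamma p^{-m}\rfloor$. We may assume $\Delta\ge1$, so $p$ is small when $\gamma$ is. Implied constants depend only on $k$. We choose a large constant $C$ first and a small $\gamma$ afterwards.

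A state is admissible if the clauses of $E$ have width $k$, each literal occurs at most $\Delta$ times in $E\cup P$, and every $u_v\le1/(2k)$. Then $\pi(A)\le2p^{|A|}$ for $|A|\le k$, and we may take $\tau=2\Delta p^{k-1}\le2\gamma$.

The rule expands a petal of width at least $m$ if there is one. Otherwise it tests a literal of a narrowest petal at level $1/(4k)$. This preserves admissibility once $p\le1/(4k)$. Take $c=0$, $a=2k$ and
\[
\Phi=\frac{|P|}{\Delta}+C\tau\sum_vu_v-\chi(P).
\]
We apply Lemmas~\ref{lem:cost} and~\ref{lem:narrow} to each kind of node.
\begin{itemize}
\item An expansion has factor at most $e^{-1/\Delta}+O(p^m)=e^{-1/\Delta}+O(\gamma/\Delta)$.
\item A partial test deletes mass at most $p\tau\le2\gamma p^{m-1}$, and has $\zeta=Cp\tau$. Its factor is at most $\exp(2C\gamma p^{m-1}-\chi_{m-1})+O(\gamma p^{m-1})$.
\item A full test deletes mass at most $\tau$ and discards a variable with $u_v\ge1/(4k)$. Its factor is at most $e^{-C\tau/(4k)}+O(\tau)$.
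\item At an $R$-node, at most $k\Delta$ petals are created, so $\Phi$ rises by at most $k+1$. The factor is at most $e^{1-k}+O(\tau)$.
\end{itemize}
All four bounds are below $1$ for $C$ large and $\gamma$ small, and none depends on the node. Lemma~\ref{lem:fptas} applies.
\end{proof}

\subsection{Even Width: The Sharp Constant}

The constant $e$ enters through the following inequality.

\begin{lemma}\label{lem:e}
Let $0<c<e$, and define $\kappa\in(0,1)$ by $\kappa e^\kappa=c$. For $b\ge0$ and $0<x\le1$,
\[
cx\bigl(b+\log(1/x)\bigr)\le\kappa\,e^{(b-1)_+}(1+cx).
\]
\end{lemma}

\begin{proof}
For every real $s$ we have $\max_{x>0}x(s-\log x)=e^{s-1}$. Taking $s=b-\kappa$ bounds the left side by $ce^{b-\kappa-1}+\kappa cx=\kappa e^{b-1}+\kappa cx$.
\end{proof}

\begin{theorem}\label{thm:even}
For each even $k\ge4$ and $\eps>0$ there is a $p_0>0$ such that $Z$ has an FPTAS on $(p,k,\Delta)$-formulas whenever $p\le p_0$ and $\Delta\le(e-\eps)p^{-k/2}$.
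\end{theorem}

\begin{proof}
Write $k=2m$. We may assume $\eps<1$ and $\Delta=\lfloor(e-\eps)p^{-m}\rfloor$. Put
\[
c=e-\eps/2,\qquad\delta=p^{1/10},\qquad a_{\max}=2k.
\]
We choose a large constant $C=C(k)$ first and a small $p_0$ afterwards. The notation $O(\cdot)$ hides constants depending on $k$, and $O_C(\cdot)$ may also depend on $C$.

\medskip\noindent\emph{Admissible states.}
The family $E$ contains \emph{long} clauses, of width $k$, and \emph{short} clauses, of width $m$. For a literal $\ell$, let $s(\ell)$ be the number of short clauses containing it. Let $n(\ell)$ be $s(\ell)$ plus the number of petals containing it. With $\ell'$ ranging over the literals of the same variable as $\ell$, define
\[
S(\ell)=s(\ell)+p\sum_{\ell'}s(\ell'),\qquad N(\ell)=n(\ell)+p\sum_{\ell'}n(\ell').
\]
A state is admissible if it satisfies the following three conditions.
\begin{enumerate}
\item[(A1)] Each literal occurs at most $\Delta$ times in $E\cup P$, and every $u_v\le4\delta$.
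\item[(A2)] Every literal has $s(\ell)\le2\delta^{-4}$.
\item[(A3)] If $\ell$ lies in a long clause, or in a petal of width at least $m$, then $S(\ell)\le\delta^{-1}$.
\end{enumerate}
By (A1), $\pi(A)\le(1+O(\delta))p^{|A|}$ for $|A|\le k$. The mass of $E$ is therefore bounded as follows.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & Clauses containing $\ell$ & Clauses at the variable of $\ell$\\
\hline\hline
any $\ell$ & $O(\delta^{-4}p^m)$ & $O(\delta^{-4}p^{m-1})$\\
\hline
$S(\ell)\le\delta^{-1}$ & $O(\delta^{-1}p^m)$ & $O(\delta^{-1}p^{m-1})$\\
\hline
\end{tabular}
\end{center}
Since $m\ge2$, we may take $\tau=O(\delta^6)$.

\medskip\noindent\emph{The rule.}
At a nontrivial $Y$-node, use the first move that applies.
\begin{enumerate}
\item If some petal has width greater than $m$, expand it.
\item If some petal is narrow, test a literal of a narrowest petal at level $3\delta$.
\item If some literal lies in at least $\delta^{-4}$ petals, test it at level $\delta$.
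\item If some long clause contains a literal with $N(\ell)>\delta^{-1}$, delete that clause.
\item Absorb $P$.
\end{enumerate}

We check that admissibility is preserved. No move increases the number of occurrences of a literal. A literal of $v$ is excluded only when $u_v<3\delta$. So (A1) persists.

Only Move~5 can increase $s$ or $S$. When an $R$-node creates petals, those of width at least $m$ come from long clauses, so they inherit (A3).

When Move~5 applies, all petals have width $m$. Each of their literals has $s(\ell)\le\delta^{-1}$ by (A3), and lies in fewer than $\delta^{-4}$ petals. So the children satisfy (A2). Move~4 does not apply, so literals of long clauses have $N(\ell)\le\delta^{-1}$. This gives (A3) for the children, which have no petals.

\medskip\noindent\emph{The weights.}
Let $P_{\le m}$ be the family of petals of width at most $m$. Define
\[
\Phi=\Bigl(\frac{|P_{\le m}|}{\Delta}-1\Bigr)_++\frac{\delta|P|}{\Delta}+\mathcal L+\sum_v\psi(u_v)-\chi(P),
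\]
where
\[
\mathcal L=C\delta p^k\sum_{g\text{ long}}\ \sum_{\ell\in g}N(\ell),\qquad
\psi(u)=Cp^{m-1}\bigl(\delta^{-2}u+\delta^{-5}(u-2\delta)_+\bigr).
\]
The term $\mathcal L$ will pay for Move~4, and $\psi$ will pay for full tests. On $[0,4\delta]$ we have $\psi=O_C(\delta^6)\le1$.

An $R$-node with $P=\emptyset$ and $|A|=m$ has $a=\sqrt\delta$. Every other $R$-node has $a=2k$. The monotonicity required for Lemma~\ref{lem:cost} holds, since every term except $-\chi$ is monotone under removing clauses and petals. It remains to bound the factor of each kind of node.

\medskip\noindent\emph{$R$-nodes.}
One new petal increases $\sum_g\sum_{\ell\in g}N(\ell)$ by at most $2k\Delta$. Indeed, each of its literals contributes $1$ to at most $\Delta$ terms and $p$ to at most $\Delta/p$ terms. Fixing $A$ creates at most $k\Delta$ petals, so $\mathcal L$ rises by $O_C(\delta\Delta^2p^k)=O_C(\delta)$.

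At most $k\Delta$ members of $E\cup P$ share a literal with $A$. Hence $\Phi$ rises by at most $k+1+O_C(\delta)$, and a node with $a=2k$ has factor at most $e^{2-k}+O(\tau)<1$.

Now let $P=\emptyset$ and $|A|=m$. A long clause leaves a petal of width at most $m$ only if it contains $A$, and at most $\Delta$ clauses do. The short clauses leave at most $2m\delta^{-4}=O(\delta\Delta)$ petals. So the first term of $\Phi$ is $O(\delta)$ at the child, and $\Phi$ rises by only $O_C(\delta)$. The factor is at most $\exp(O_C(\delta)-\sqrt\delta)+O(\delta^6)<1$.

\medskip\noindent\emph{Move 1.}
The potential of the $Y$-child is lower by at least $\delta/\Delta$. The factor is at most $e^{-\delta/\Delta}+O(p^{m+1})$. This is below $1$, because $\delta/\Delta\ge\delta p^m/3$ and $p=\delta^{10}$.

\medskip
In Moves~2 and~3 every petal has width at most $m$. Hence no branch increases any of the first three terms of $\Phi$.

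\medskip\noindent\emph{Move 2.}
A partial test increases $\sum_v\psi(u_v)$ by at most $2C\delta^{-5}p^m$. By Lemmas~\ref{lem:cost} and~\ref{lem:narrow} and the first row of the table, its factor is at most
\[
\exp\bigl(2C\delta^5p^{m-1}-(p/20)^{m-1}\bigr)+O(\delta^6p^{m-1})<1.
\]
A full test discards a variable with $\psi(u_v)\ge\psi(3\delta)\ge C\delta^{-4}p^{m-1}$. Its factor is at most
\[
\exp(-C\delta^{-4}p^{m-1})+O(\delta^{-4}p^{m-1}),
\]
which is below $1$ for $C$ large.

\medskip\noindent\emph{Move 3.}
All petals have width $m$. So $\chi=0$ at the parent, and by (A3) the second row of the table applies.

In a partial test $u_v<\delta$, so excluding the literal increases $\psi(u_v)$ by only $C\delta^{-2}p^m$. The same branch loses at least $\delta^{-4}$ petals. Its potential therefore falls by at least
\[
\delta^{-3}/\Delta-C\delta^{-2}p^m\ge\delta^{-3}p^m/4.
\]
This branch has $\hat w_i\ge1-16p\ge1/2$, and the other branch has weight at most $W$. The factor is at most $1-\delta^{-3}p^m/16+O(\delta^{-1}p^m)<1$.

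A full test discards a variable with $\psi(u_v)\ge C\delta^{-1}p^{m-1}$. Its factor is at most $\exp(-C\delta^{-1}p^{m-1})+O(\delta^{-1}p^{m-1})$, which is below $1$ for $C$ large.

\medskip\noindent\emph{Move 4.}
Deleting the clause lowers $\mathcal L$ by at least $Cp^k$. The factor is at most $e^{-Cp^k}+O(p^k)$, which is below $1$ for $C$ large.

\medskip\noindent\emph{Move 5.}
Let $b=|P|/\Delta$. Let $r_i$ be the values of the children in \eqref{eq:absorb}, so that $x=\prod_i(1-\pi(T_i)r_i)$. Since $\Delta\pi(T_i)\le c$ for small $p$, we have
\[
\sum_i\pi(T_i)\le cb,\qquad\sum_i\pi(T_i)r_i\le\log(1/x).
\]
Turning a petal into a short clause does not change $N$. Each child has no petals and has $a=\sqrt\delta$, so its weight is at most $We^{\sqrt\delta-(b-1)_+}$. Therefore
\begin{align*}
|\dot x|&\le x\sum_i\frac{\pi(T_i)(1+cr_i)}{1-\pi(T_i)r_i}\;We^{\sqrt\delta-(b-1)_+}\\
&\le(1+O(p^m))\;cx\bigl(b+\log(1/x)\bigr)\;We^{\sqrt\delta-(b-1)_+}\\
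&\le(1+O(p^m))\,e^{\sqrt\delta}\,\kappa\,(1+cx)W,
\end{align*}
where the last step is Lemma~\ref{lem:e}. As $\kappa<1$ depends only on $\eps$, the factor is below $1$ for small $p$.

\medskip
We have obtained finitely many bounds, each below $1$ and each independent of the node. So Condition $(\star)$ holds. The nodes at which the algorithm starts have $\Phi=0$, and Lemma~\ref{lem:fptas} completes the proof.
\end{proof}

\section{Application to Colorings and the Hard-Core Model}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for every $k\ge3$ and $\eps>0$, the following holds for all sufficiently small $p$. Consider $k$-uniform hypergraphs of maximum degree at most $\Delta$. The problem is either to count proper $q$-colorings, with $p=1/q$, or to compute the hard-core partition function at a rational activity $\lambda$, with $p=\lambda/(1+\lambda)$.
\begin{enumerate}
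\item For even $k$, there is an FPTAS if $\Delta\le(e-\eps)p^{-k/2}$. There is no FPRAS if $\Delta\ge(e+\eps)p^{-k/2}$, unless $\mathrm{NP}=\mathrm{RP}$.
\item For odd $k$, there is an FPTAS if $\Delta\le\gamma_kp^{-(k+1)/2}$. There is no FPRAS if $\Delta\ge C_0p^{-(k+1)/2}$, unless $\mathrm{NP}=\mathrm{RP}$. For colorings with $k=3$, the hardness statement assumes that $q$ is even.
\end{enumerate}
\end{theorem}

The algorithms are given by Theorems~\ref{thm:odd} and~\ref{thm:even}. For hardness we replace vertices by blocks of $\lfloor k/2\rfloor$ variables, as in \cite{BGGGS,GGW}. We use many blocks per vertex, which makes the colors nearly independent and yields the constant $e$. We need two known results, both of which assume $\mathrm{NP}\ne\mathrm{RP}$.

\begin{itemize}
\item \emph{Sly and Sun} \cite{SS}. Let $D\ge3$ and $\lambda_*>\lambda_c(D)$. There is a $\xi>0$ such that no randomized polynomial-time algorithm approximates the hard-core partition function $Z_G(\lambda_*)$ of $n$-vertex $D$-regular graphs $G$ within a factor $e^{\xi n}$.
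\item \emph{Galanis, \v Stefankovi\v c and Vigoda} \cite{GSV}. Let $q\ge4$ be even and $0\le B<(D-q)/D$. There is no FPRAS on $D$-regular graphs for the $q$-state Potts model in which each monochromatic edge has weight $B$.
\end{itemize}

\begin{proof}[Proof of the hardness statements]
First take colorings with $k=3$. Replace each edge $xy$ of a $2q$-regular graph by $q$ triples $\{x,y,z\}$, each with its own new vertex $z$. The maximum degree is $2q^2$. Summing over the new vertices gives, up to a known factor, the Potts model with $B=(1-1/q)^q<1/2$. The second result above applies.

In the remaining cases put $h=\lfloor k/2\rfloor$. Let $J$ be the number of literals per variable, so $J=q$ for colorings and $J=1$ for the hard-core model. Since $D\lambda_c(D)\to e$, we can fix $D$ and $\nu$ such that $D\nu<e+\eps$ and $\lambda_*=e^\nu-1$ is a rational number greater than $\lambda_c(D)$. For odd $k$ we make this choice with $\eps=1$. Let $\xi$ be given by the first result above.

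Put $t=\lfloor\nu p^{-h}\rfloor$. As $p\to0$ we have $tp^h\to\nu$ and $Jp^h\to0$. Also $J=O(\sqrt t)$, because $h\ge2$ for colorings. Below, $o(1)$ refers to this limit and is uniform in the input graph.

\emph{The construction.} Given a $D$-regular graph $G$ on $n$ vertices, replace each vertex $x$ by a group of $t$ disjoint blocks of $h$ vertices. For each edge $xy$, and each pair of blocks $B,B'$ from the groups of $x$ and $y$, do the following.
\begin{itemize}
\item If $k$ is even, add the edge $B\cup B'$, and set $\omega=0$.
\item If $k$ is odd, add $M=\lceil C_1/p\rceil$ edges $B\cup B'\cup\{z\}$, each with its own new vertex $z$. Set $\omega=(1-p)^M\le e^{-C_1}$. The constant $C_1$ is chosen below.
\end{itemize}
The maximum degree is $Dt\le(e+\eps)p^{-k/2}$ in the first case and $DtM=O(p^{-(k+1)/2})$ in the second.

For $a\in\{1,\dots,J\}$, let $n_{x,a}$ count the blocks of group $x$ in which every variable takes its $a$th designated value. With the convention $0^0=1$, the formula of this hypergraph satisfies
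\[
Z=\mathbb E\prod_{a=1}^J\ \prod_{xy\in E(G)}\omega^{\,n_{x,a}n_{y,a}}.
\]
Write $Z(\mathbf t)$ for the same expression with group sizes $\mathbf t=(t_x)$. It is nonincreasing in each $t_x$.

\emph{Poisson group sizes.} Suppose the $t_x$ are independent Poisson variables of mean $t'$. Then the $n_{x,a}$ are independent Poisson variables of mean $\nu'=t'p^h$. Hence $\mathbb EZ(\mathbf t)=f_\omega(\nu')^J$, where $f_\omega$ is the expectation for a single value of $a$.

We have $f_0(\nu')=e^{-\nu'n}Z_G(e^{\nu'}-1)$, so $\log f_0$ has derivative $O(n)$ near $\nu$. Removing a vertex of $G$ increases $f_0$ by a factor of at most $e^{\nu'}$. Summing over the set of edges with both counts positive therefore gives
\[
f_0(\nu')\le f_\omega(\nu')\le f_0(\nu')\,(1+\omega e^{2\nu'})^{Dn/2}.
\]

\emph{Fixed group sizes.} Let $\mathbf t_\pm$ have independent Poisson coordinates of mean $(1\pm1/\log t)t$. Each coordinate of $\mathbf t_-$ is at most $t$ with probability $1-o(1)$. So $\mathbb EZ(\mathbf t_-)\ge(1-o(1))^nZ$.

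Each coordinate of $\mathbf t_+$ is less than $t$ with probability $\beta\le\exp(-\Omega(t/\log^2t))$. Emptying a group of size $t$ increases $Z(\cdot)$ by a factor of at most $K=(1-Jp^h)^{-t}=e^{O(J)}$. So $\mathbb EZ(\mathbf t_+)\le(1+\beta K)^nZ$. Moreover $\beta K=o(1)$, because $J=O(\sqrt t)$.

Combining these estimates,
\[
\bigl|J^{-1}\log Z+\nu n-\log Z_G(\lambda_*)\bigr|\le\bigl(O(\omega)+o(1)\bigr)n.
\]
For $C_1$ large and $p$ small, the right side is at most $\xi n/2$. An FPRAS for $Z$ would then approximate $Z_G(\lambda_*)$ within a factor $e^{\xi n}$, which is impossible unless $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\section{Boolean Satisfiability}\label{sec:sat}

Theorem~\ref{thm:even} takes $p\to0$ with $k$ fixed. The same framework also handles $p=1/2$ with constants independent of $k$, at the price of the sharp leading constant.

\begin{theorem}\label{thm:sat}
There is an absolute constant $\gamma>0$ with the following property. For every $k$, there is an FPTAS for counting the satisfying assignments of $k$-CNF formulas in which each clause has $k$ distinct variables and each variable occurs in at most $\gamma2^{k/2}$ clauses.
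\end{theorem}

\begin{proof}
Let $\Delta=\lfloor\gamma2^{k/2}\rfloor$. We may assume $\Delta\ge1$, which forces $k\ge16$ when $\gamma$ is small. Implied constants are absolute.

In an admissible state, $X=\emptyset$, the clauses of $E$ have width $k$, petals have width less than $k$, and each \emph{variable} occurs at most $\Delta$ times in $E\cup P$. The proof of Lemma~\ref{lem:fptas} applies unchanged to this class of formulas. We may take $\tau=\Delta2^{-k}$, so that $\tau\le\gamma^2/\Delta$ and $k\tau=O(\gamma)$.

The rule expands a petal of width greater than $3k/4$ if there is one. Otherwise it tests a literal of some petal at level $0$, which is always a full test. Take $c=0$, $a=2$ and
\[
\Phi=\sum_{T\in P}\frac{k-|T|}{k\Delta}.
\]

Fixing $A$ raises $\Phi$ by at most $1$, so an $R$-node has factor at most $e^{-1}+O(\gamma)$. An expansion has factor at most $e^{-1/(k\Delta)}+O(2^{-3k/4})$. This is below $1$, because $k\Delta2^{-3k/4}=O(\gamma)$.

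Now suppose the two literals of the tested variable lie in $\alpha_0\Delta$ and $\alpha_1\Delta$ petals. Then $\sigma=\alpha_0+\alpha_1$ lies in $[1/\Delta,1]$. Every petal has $k-|T|\ge k/4$, so outcome $i$ changes $\Phi$ by at most $z_i=\alpha_i/k-\alpha_{1-i}/4$. We have $z_0+z_1\le-3\sigma/16$ and $|z_i|\le\sigma/4$. Using $e^z\le1+z+z^2$,
\[
\tfrac12(e^{z_0}+e^{z_1})\le1-\frac{3\sigma}{32}+\frac{\sigma}{16}\le1-\frac1{32\Delta}.
\]
The deletions before the test add $O(\tau)=O(\gamma^2/\Delta)$ to the factor. So Condition $(\star)$ holds for small $\gamma$.
\end{proof}

For even $k$, Theorem~\ref{thm:sat} matches the hardness bound $5\cdot2^{k/2}$ of \cite{BGGGS} up to an absolute constant. We do not know whether the sharp constant is again $e$. The proof of Theorem~\ref{thm:even} needs consecutive widths to differ in probability by a large factor, and this fails at $p=1/2$.

\end{document}
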